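\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{times}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}

\title[Anosov diffeomorphisms of products and fiber bundles]
{Anosov diffeomorphisms of products and fiber bundles.\\ Negative curvature and arbitrary fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

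\begin{document}

\begin{abstract}
We prove that the product of a closed negatively curved manifold with an arbitrary closed manifold supports no Anosov diffeomorphism. Neither transitivity nor orientability is assumed, and the negatively curved factor may be a surface. This answers the question of Gogolev and Lafont on products of two surfaces. More generally, a closed manifold that fibers over a negatively curved manifold supports no transitive Anosov diffeomorphism, and none at all if the base has dimension at least three or the monodromy is finite.
\end{abstract}

\maketitle

\section{Introduction}

A diffeomorphism $f$ of a closed Riemannian manifold $X$ is {\em Anosov} if $TX$ is the direct sum of two $df$-invariant subbundles $E^s$ and $E^u$ such that some iterate of $df$ contracts $E^s$ and expands $E^u$. It is {\em transitive} if it has a dense orbit.

The only closed manifolds known to carry such maps are homeomorphic to infranilmanifolds, and the problem of Anosov and Smale~\cite{Smale} is to decide whether there are others. Negative curvature is a known obstruction. Whether it remains one after taking a product has been decided only for special second factors or special diffeomorphisms:

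\begin{thm}\label{known}
Let $M$ be a closed manifold of dimension at least two.
\begin{itemize}
\item[(a)] {\normalfont(Yano \cite{Yano}, Gogolev-Lafont \cite{GL}).} If $M$ is negatively curved, then it supports no Anosov diffeomorphism.
\item[(b)] {\normalfont(Gogolev-Lafont \cite{GL}, Neofytidis \cite{NeoII}).} If $M$ is aspherical, $\pi_1(M)$ has trivial center and finite outer automorphism group, and $N$ is an infranilmanifold, then $M\times N$ supports no Anosov diffeomorphism. This applies to negatively curved $M$ of dimension at least three.
\item[(c)] {\normalfont(Neofytidis \cite{NeoI}).} For $M$ negatively curved and $N$ a rational homology sphere, no Anosov diffeomorphism of $M\times N$ with orientable $E^s$ and $E^u$ is transitive.
\item[(d)] {\normalfont(Zhang \cite{Zhang}).} On a product of two closed hyperbolic surfaces, no transitive Anosov diffeomorphism with global product structure is homotopic to a product of pseudo-Anosov maps.
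\end{itemize}
\end{thm}

Products with spheres are studied in~\cite{GH}. Surface factors are the hardest to handle, because their mapping class groups are infinite. In particular, these results leave open the following question; see also \cite[Problem 1.2]{Neo4}.

\begin{que}[Gogolev-Lafont {\cite[Section 7.2]{GL}}]\label{q:GL}
Can a product of two closed aspherical surfaces carry an Anosov diffeomorphism if one of the factors is hyperbolic?
\end{que}

Our main result removes all restrictions on the second factor and on the diffeomorphism. Throughout, negatively curved manifolds have dimension at least two.

\begin{thm}\label{t:main1}
Let $M$ be a closed negatively curved manifold and let $N$ be any closed manifold. Then $M\times N$ supports no Anosov diffeomorphism.
\end{thm}

By \cite[Theorem 1.1]{Neo4}, a closed $4$-manifold with a Thurston geometry and a transitive Anosov diffeomorphism is finitely covered by a product of two aspherical surfaces. Hence we obtain:

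\begin{cor}
The answer to Question \ref{q:GL} is negative. A closed geometric $4$-manifold that supports a transitive Anosov diffeomorphism is finitely covered by $T^4$.
\end{cor}

Theorem \ref{t:main1} is a special case of a result on fiber bundles. We say that a bundle has {\em finite monodromy} if the fundamental group of the base has finite image in the group of homotopy classes of self-equivalences of the fiber.

\begin{thm}\label{t:main2}
Let $X$ be a closed manifold which is a smooth fiber bundle over a closed negatively curved manifold $M$. Then $X$ supports no transitive Anosov diffeomorphism. If $\dim M\geq3$, or if the monodromy is finite, then $X$ supports no Anosov diffeomorphism.
\end{thm}

The same method frees Theorem \ref{known} (b) from the assumption on $N$ when the group is residually finite.

\begin{thm}\label{t:main3}
Let $M$ be a closed aspherical manifold of positive dimension such that $\pi_1(M)$ is residually finite, has trivial center and has finite outer automorphism group. Then $M\times N$ supports no Anosov diffeomorphism, for any closed manifold $N$.
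\end{thm}

\begin{rem}
We do not know whether transitivity can be dropped from Theorem \ref{t:main2} altogether. The proof leaves one possibility: the base is a surface, the monodromy is infinite, and the diffeomorphism is not transitive and induces, up to iterates and finite covers, a reducible mapping class of infinite order.
\end{rem}

\subsection*{Outline of the paper}
Section \ref{s:prelim} contains preliminaries. In Section \ref{s:intersect} we show that stable and unstable sets of maximal entropy are disjoint whenever they can be pulled apart by a compactly supported homotopy. This suffices when the base has dimension at least three. In Section \ref{s:pA} we combine it with Nielsen-Thurston theory to exclude pseudo-Anosov behavior on a base surface. Section \ref{s:proofs} completes the proofs and gives examples.

\section{Entropy, Nielsen classes and the fiber subgroup}\label{s:prelim}

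Ambient manifolds and fibers are smooth and connected, and homology has real coefficients. For shadowing, specification, spectral decomposition and the growth of periodic points we refer to~\cite{KH}.

Let $f\colon X\to X$ be Anosov, $d=\dim X$ and $u=\dim E^u$. By structural stability we may take $f$ to be $C^\infty$. Some iterate of $f$ lifts to any given finite cover, and iterates and finite lifts of transitive Anosov diffeomorphisms are transitive. We therefore {\em assume that $E^s$ and $E^u$ have $f$-invariant orientations}. Then all fixed points of $f^n$, $n\geq1$, have index $(-1)^u$, and all intersections of unstable with stable leaves have the same sign. We choose the metric and $\kappa<1$ so that $\|df|_{E^s}\|\leq\kappa$ and $\|df^{-1}|_{E^u}\|\leq\kappa$.

Coverings of $X$ carry the lifted metric and foliations. For small $\varepsilon>0$ and sufficiently close points $x,y$, the local leaves $W^u_\varepsilon(x)$ and $W^s_\varepsilon(y)$ meet in a single point $[x,y]$. This implies the following fact, and the one with $s$ and $u$ interchanged:
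\begin{itemize}
\item[(P)] If the closure of a union of unstable leaves meets a stable leaf, then so does the union itself.
\end{itemize}

\subsection{Entropy and volume}
Let $Y\to X$ be a covering and let the diffeomorphism $F\colon Y\to Y$ be a lift of $f$. A {\em basic set} of $F$ is a compact, locally maximal, transitive invariant set $\Lambda$. We write $h(\Lambda)$ for its topological entropy and $W^u(\Lambda)$, $W^s(\Lambda)$ for the unions of the leaves through its points.

\begin{lem}\label{l:lower}
Let $\Lambda$ be a mixing basic set, $y\in W^u(\Lambda)$, $\varepsilon>0$ and $0<\nu<e^{h(\Lambda)}$. There is a compact disc $\Delta$ in a leaf of $W^u(\Lambda)$ such that $F^n(\Delta)\cap W^s_\varepsilon(y)$ has at least $\nu^n$ points for all large $n$.
\end{lem}
\begin{proof}
Replacing $y$ by a backward iterate, we may assume that it is as close as we like to a point $y_0\in\Lambda$. Fix $x_0\in\Lambda$. By specification, every orbit segment in $\Lambda$ is shadowed by an orbit which is near $x_0$ a fixed time earlier and near $y_0$ a fixed time later. Taking brackets at both ends, we make this orbit start in $\Delta=W^u_\varepsilon(x_0)$ and end in $W^s_\varepsilon(y)$. Separated segments give distinct orbits, and the claim follows from the definition of entropy.
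\end{proof}

The next two statements are in the spirit of Shub-Williams~\cite{SW} and Ruelle-Sullivan~\cite{RS}, and we claim no novelty for them.

\begin{lem}\label{l:upper}
Let $C\subset Y$ be compact and $C_n=\bigcap_{j=0}^nF^{-j}(C)$. Suppose that every invariant probability measure supported in $C$ has entropy at most $h$, and let $\nu>e^h$.
\begin{itemize}
\item[(a)] If $\Delta$ is a compact disc in an unstable leaf, then $F^n(\Delta\cap C_n)$ has leafwise volume $O(\nu^n)$.
\item[(b)] $\int_{C_n}\|\bigwedge^k dF^n\|\,d\!\vol=O(\kappa^{n|k-u|}\nu^n)$ for every $k$.
\end{itemize}
\end{lem}
\begin{proof}
The set $C_n$ is covered by $O(\nu^n)$ Bowen balls of length $n$ and fixed small radius. Otherwise Misiurewicz's proof of the variational principle \cite[Section 4.5]{KH}, applied to separated subsets of $C_n$, would give an invariant measure on $C$ of entropy greater than $h$. The map $F^n$ sends the intersection of a Bowen ball and a local unstable leaf into a local unstable leaf. This proves (a).

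Let $J_n$ be the Jacobian of $dF^n|_{E^u}$. Decomposing $\bigwedge^k(E^u\oplus E^s)$ gives $\|\bigwedge^kdF^n\|=O(\kappa^{n|k-u|}J_n)$. In a chart, slice a Bowen ball by parallel $u$-dimensional discs tangent to the unstable cone. The Jacobian of $F^n$ along a slice is uniformly comparable to $J_n$, because projection along $E^s$ commutes with $dF$. By the graph transform, the image of a slice lies in a graph of bounded slope and size. By Fubini's theorem, the integral of $J_n$ over a Bowen ball is therefore uniformly bounded. This proves (b).
\end{proof}

\begin{cor}\label{c:gap}
The eigenvalues of maximal modulus of $f_*$ on $H_*(X)$ occur only in degree $u$.
\end{cor}
\begin{proof}
Let $h$ be the entropy of $f$. Apply Lemma \ref{l:upper} (b) to the integrals $\int_X\theta\wedge(f^n)^*\omega$, where $\theta$ and $\omega$ are closed forms. It shows that the spectral radius in degrees $k\neq u$ is at most $\kappa e^h$. The Lefschetz number of $f^n$ is $\pm\#\Fix(f^n)$, so the spectral radius on $H_*(X)$ is at least $e^h$.
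\end{proof}

\subsection{Nielsen classes}\label{ss:bundles}
Let $p\colon X\to M$ be a smooth bundle with fiber $N$ over a closed aspherical manifold, and put $\Gamma=\pi_1(M)$. We say that $f$ {\em descends} if it preserves the kernel of $\pi_1(X)\to\Gamma$. Then $f$ induces an outer automorphism of $\Gamma$, and $p\circ f\simeq\varphi\circ p$ for every $\varphi\colon M\to M$ inducing the same outer automorphism.

A finite cover $X'$ of $X$ is a bundle with connected fiber $N'$ over the finite cover $M'$ of $M$ defined by the image of $\pi_1(X')$. If $f$ descends, then so does a lift of an iterate. If the outer automorphism has finite order, this remains true for $M'$, since every element of $\Gamma$ has a power in $\pi_1(M')$. Finally, a loop in $M'$ whose monodromy on $N$ is homotopic to the identity acts on $N'$, up to homotopy, by a deck transformation. So if $p$ has finite monodromy, then after a further finite cover $\pi_1(M')$ acts trivially on $H_*(N')$. Thus our orientability assumption costs nothing in what follows.

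Let $\hat p\colon\wh X\to\widetilde M$ be the pullback of $p$ to the universal cover, so that $\wh X\cong\widetilde M\times N$. Suppose that $f$ descends, and let $G\supset\Gamma$ be the group of all lifts to $\wh X$ of powers of $f$. If $g\in G$ covers $f^n$, $n\geq1$, then lifting the homotopy gives a lift $\varphi_g$ of $\varphi^n$ and a bounded homotopy from $\hat p\circ g$ to $\varphi_g\circ\hat p$.

\begin{lem}\label{l:Nielsen}
If $g\in G$ covers $f^n$, $n\geq1$, and has a fixed point, then $\varphi_g$ has a fixed point.
\end{lem}
\begin{proof}
The projection of $\Fix(g)$ to $X$ is a union of Nielsen classes of $f^n$. Its total index is not zero, since all indices agree, and it is invariant under homotopies of $f^n$ lifted to $g$; see~\cite{Jiang}. By the homotopy lifting property of $p$, such a homotopy deforms $g$ to a map $g'$ with $\hat p\circ g'=\varphi_g\circ\hat p$. So $g'$ has a fixed point, and hence so does $\varphi_g$.
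\end{proof}

\subsection{Invariance of the fiber subgroup}
Let $\Gamma$ be a non-cyclic torsion-free hyperbolic group and $\pi$ a finitely generated group. We use two results of Sela.
\begin{itemize}
\item[(S1)] \cite[Theorem 1.22]{Sela}. Every system of equations over $\Gamma$ in finitely many variables is equivalent to a finite subsystem. Consequently $\Gamma$ is Hopfian, and the topology on $\Hom(\pi,\Gamma)$ generated by the closed sets $\{\rho:\rho(w)=1\}$, $w\in\pi$, is Noetherian.
\item[(S2)] \cite{Sela}, \cite[Theorem 3.9]{GW}. Let $\rho_i\colon\pi\to\Gamma$ be pairwise non-conjugate homomorphisms such that each $w\in\pi$ is killed either by almost all $\rho_i$ or by only finitely many. Let $K_\infty$ consist of the elements of the first kind. If $\pi/K_\infty$ is not abelian, then it splits non-trivially over a trivial or cyclic subgroup.
\end{itemize}

\begin{prop}\label{p:descend}
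Some iterate of $f$ descends in each of the following cases.
\begin{itemize}
\item[(a)] $M$ is negatively curved.
\item[(b)] $X=M\times N$, and $\Gamma$ is residually finite with trivial center.
\end{itemize}
\end{prop}
\begin{proof}
Let $\alpha$ be an automorphism of $\pi=\pi_1(X)$ induced by $f$. Let $K$ be the kernel of the epimorphism $\rho\colon\pi\to\Gamma$. It is a quotient of $\pi_1(N)$, hence finitely generated.

(a) Suppose that the maps $\rho\alpha^n$, $n\geq0$, have pairwise distinct kernels. The closures $Z_m$ of $\{\rho\alpha^n:n\geq m\}$ decrease, so they stabilize by (S1). Precomposition with $\alpha$ is a homeomorphism taking $Z_m$ to $Z_{m+1}$, so all $Z_m$ are equal and contain $\rho$. Thus for each finite subset of $\pi\setminus K$ there are arbitrarily large $n$ such that $\rho\alpha^n$ kills none of its elements. A diagonal argument gives a sequence $\rho_i=\rho\alpha^{n_i}$ as in (S2) with $K_\infty\subset K$.

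The group $L=\pi/K_\infty$ surjects onto $\Gamma$. By (S2) it acts minimally and non-trivially on a tree with one orbit of edges and cyclic, possibly trivial, edge groups. Suppose that the finitely generated normal subgroup $K/K_\infty$ has no fixed point. Its minimal subtree is then $L$-invariant, so $K/K_\infty$ acts on the whole tree with finitely many orbits of edges. This makes $\Gamma=\pi/K$ virtually cyclic, which is false. Hence $K/K_\infty$ has a fixed point. By normality it acts trivially, so it is cyclic. For large $i$, the group $\rho_i(K)$ is then an abelian normal subgroup of $\Gamma$, and so it is trivial. Since $\Gamma$ is Hopfian, $\ker\rho_i=K$, a contradiction.

(b) As $\Gamma$ has finite cohomological dimension, it is a finite product of non-trivial, directly indecomposable groups $\Gamma_j$. Let $\rho_j\colon\pi\to\Gamma_j$ be the projection, so that $\pi=\Gamma_j\times K_j$ with $K_j=\ker\rho_j$. Choose a non-trivial finite quotient $Q$ of $\Gamma_j$. Since $\Hom(\pi,Q)$ is finite, some $\alpha^n$, $n\geq1$, fixes the composite $\pi\to\Gamma_j\to Q$. Thus $\rho_j\alpha^{\pm n}(\Gamma_j)\neq1$. This subgroup commutes with $\rho_j\alpha^{\pm n}(K_j)$, and the two generate the centerless indecomposable group $\Gamma_j$. Hence $\rho_j\alpha^{\pm n}(K_j)=1$, that is, $\alpha^n(K_j)=K_j$. So a power of $\alpha$ preserves $K=\bigcap_jK_j$.
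\end{proof}

\section{Intersections of stable and unstable leaves}\label{s:intersect}

Ruelle and Sullivan~\cite{RS} showed that large pieces of stable and unstable leaves behave like cycles which intersect positively. We need a quantitative form of this idea in non-compact coverings.

\subsection{Separable sets}
Let $\wh X\to X$ be any covering.

\begin{defn}
Two subsets $Z,Z'\subset\wh X$ are {\em separable} if there are smooth maps $\psi,\psi'\colon\wh X\to\wh X$, joined to the identity by smooth homotopies which are stationary outside a compact set, such that $\psi(Z)$ and $\psi'(Z')$ are a positive distance apart.
\end{defn}

For a union $P$ of pieces of leaves, $P_r$ denotes its leafwise $r$-neighborhood. Volumes are leafwise.

\begin{prop}\label{p:count}
Let $Z$ be a union of unstable leaves and $Z'$ a union of stable leaves, and suppose that they are separable. Then there are a compact set $C\subset\wh X$ and a constant $c$ such that
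\[
\#(P\cap P')\leq\frac cr\,\vol(C\cap P_r)\,\vol(C\cap P'_r)
\]
for all $r\geq1$ and all locally finite unions $P\subset Z$, $P'\subset Z'$ of compact leafwise discs.
\end{prop}
\begin{proof}
Choose a small $\varepsilon\leq1/4$. Then choose $\delta>0$ smaller than the distance between $\psi(Z)$ and $\psi'(Z')$, and so small that $[x,y]\in W^u_\varepsilon(x)\cap W^s_\varepsilon(y)$ is defined for $d(x,y)\leq\delta$. Let $\omega$ be a Thom form of the diagonal in $\wh X\times\wh X$, supported in $\{d(x,y)\leq\delta/2\}$. The homotopy formula gives
\[
\omega-(\psi\times\psi')^*\omega=d\beta .
\]
The form $\beta$ has compact support: it vanishes at $(x,y)$ unless one of the two points is moved by its homotopy and their tracks come $\delta$-close. Also, $(\psi\times\psi')^*\omega$ vanishes on $Z\times Z'$. Choose a compact $C$ such that $C\times C$ contains $\supp\beta$. Then $\omega=d\beta$ on $Z\times Z'$, and there it vanishes outside $C\times C$.

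Let $\mathcal U$ and $\mathcal S$ be the unions of the countably many leaves containing $P$ and $P'$, regarded as oriented manifolds. The subset $\{d(x,y)<\delta\}$ of $\mathcal U\times\mathcal S$ is the disjoint union of the open sets
\[
Q_z=\{(x,y): d(x,y)<\delta,\ [x,y]=z\}\subset W^u_\varepsilon(z)\times W^s_\varepsilon(z),\qquad z\in\mathcal U\cap\mathcal S.
\]
The restriction of $\omega$ to $Q_z$ has compact support. Moreover $Q_z$ meets the diagonal only at $(z,z)$, transversally and with a sign independent of $z$. So, with the appropriate sign of $\omega$, we have $\int_{Q_z}\omega=1$ for all $z$.

Choose a smooth $\chi\colon\mathcal U\to[0,1]$ which equals $1$ on $P$, is supported in $P_{r/2}$ and satisfies $|d\chi|\leq4/r$. Choose $\chi'$ on $\mathcal S$ in the same way. Put
\[
I=\int_{\mathcal U\times\mathcal S}\chi(x)\chi'(y)\,\omega,\qquad v=\vol(C\cap P_r)\vol(C\cap P'_r).
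\]
By local finiteness, $\chi\chi'\beta$ has compact support in $\mathcal U\times\mathcal S$. Stokes' theorem gives
\[
|I|=\Bigl|\int d(\chi\chi')\wedge\beta\Bigr|=O(v/r).
\]
On $Q_z$, the difference $\chi(x)\chi'(y)-\chi(z)\chi'(z)$ is $O(1/r)$, and it vanishes outside $P_r\times P'_r$. Hence
\[
\#(P\cap P')\leq\sum_z\chi(z)\chi'(z)=I+O(v/r)=O(v/r).
\]
The implied constants depend only on $\omega$ and $\beta$.
\end{proof}

\begin{thm}\label{t:disjoint}
Let $\wh X\stackrel q\to Y\to X$ be coverings, $\gamma$ a deck transformation of $\wh X\to X$, and $F$ a lift of $f$ to $Y$. Assume that for each compact subset of $Y$, the orbit segments which begin and end in it stay in a compact set. Let $\Lambda,\Lambda'$ be mixing basic sets whose entropy is maximal among all compact $F$-invariant sets. If $\gamma q^{-1}(W^u(\Lambda))$ and $q^{-1}(W^s(\Lambda'))$ are separable, then they are disjoint.
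\end{thm}
\begin{proof}
Let $\mu=e^{h(\Lambda)}=e^{h(\Lambda')}$, and choose $0<\nu_-<\mu<\nu_+$ with $\kappa\nu_+^2<\nu_-^2$. Suppose that $z$ lies in both sets. Lemma \ref{l:lower}, applied to $F$ and $F^{-1}$, gives leafwise discs $\Delta\subset W^u(\Lambda)$ and $\Delta'\subset W^s(\Lambda')$ such that, for large $n$, the sets
\[
P=\gamma q^{-1}(F^n\Delta),\qquad P'=q^{-1}(F^{-n}\Delta')
\]
contain at least $\nu_-^n$ points of $W^s_\varepsilon(z)$ and of $W^u_\varepsilon(z)$ respectively. The brackets of these points are pairwise distinct. After enlarging $\Delta$ and $\Delta'$ once, they lie in $P\cap P'$. Thus $\#(P\cap P')\geq\nu_-^{2n}$.

Take $r=\kappa^{-n}$. Then $P_r\subset\gamma q^{-1}(F^n\Delta_1)$, where $\Delta_1$ is the $1$-neighborhood of $\Delta$. The map $q$ has bounded multiplicity on compact sets. So the assumption on orbit segments and Lemma \ref{l:upper} (a) give $\vol(C\cap P_r)=O(\nu_+^n)$, and similarly for $P'$. Proposition \ref{p:count} yields $\nu_-^{2n}=O(\kappa^n\nu_+^{2n})$, which is absurd.
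\end{proof}

\subsection{Finite order on the base}
For $M=S^1$, the following application is due to Hirsch~\cite{Hirsch}.

\begin{thm}\label{t:inner}
Let the closed manifold $X$ be a smooth bundle over a closed aspherical manifold $M$ of positive dimension. No Anosov diffeomorphism of $X$ descends to an element of finite order in $\Out(\pi_1(M))$.
\end{thm}
\begin{proof}
Suppose that $f$ does. In the notation of Section \ref{ss:bundles}, we may assume that $\varphi=\id$. Let $F\in G$ be the lift of $f$ with $\varphi_F=\id$. It commutes with $\Gamma$, so $R_0=\sup_x d(x,Fx)$ is finite. By Lemma \ref{l:Nielsen}, $\gamma F^n$ has no fixed point for $1\neq\gamma\in\Gamma$ and $n\geq1$. So every lift of a fixed point of $f^n$ is fixed by $F^n$.

We now argue as in Liv\v sic's theorem. By the closing lemma, there is $\delta>0$ such that $d(x,F^nx)\leq1$ whenever the projections of $x$ and $F^nx$ to $X$ are $\delta$-close. Partition $X$ into $m$ sets of diameter less than $\delta$. Given an orbit segment, jump to its last visit to the set in which it starts, take one more step, and repeat. This ends after at most $m$ rounds. Hence every $F$-orbit has diameter at most $m(1+R_0)$.

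By the local product structure, the closure of the periodic points of $F$ is partitioned into relatively open homoclinic classes, as in the spectral decomposition. The bound on orbits shows that each class is compact, hence a basic set, and that its stable and unstable sets are bounded. Take a class $\Lambda$ over a basic set of $f$ of maximal entropy. Its image is open, closed and invariant in that basic set, so it is the whole set. Finite-to-one factor maps preserve entropy, so $\Lambda$ has maximal entropy among compact $F$-invariant sets. Passing to an iterate and to a piece of $\Lambda$, we may assume that $\Lambda$ is mixing.

Since $\widetilde M$ is contractible, a bounded subset of $\wh X\cong\widetilde M\times N$ can be moved into any prescribed fiber by a compactly supported homotopy. So $W^u(\Lambda)$ and $W^s(\Lambda)$ are separable. Both contain $\Lambda$, which contradicts Theorem \ref{t:disjoint} with $Y=\wh X$.
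\end{proof}

\section{Pseudo-Anosov pieces}\label{s:pA}

In this section $M=\Sigma$ is a closed oriented hyperbolic surface and $f$ descends. After passing to an iterate, we can take for $\varphi$ an orientation preserving homeomorphism in Thurston's normal form~\cite{Thurston}. It preserves finitely many disjoint subsurfaces, on each of which it represents a pseudo-Anosov class. On their complement it is a {\em multitwist}, that is, a possibly empty product of powers of Dehn twists about disjoint curves.

\begin{thm}\label{t:pA}
The map $\varphi$ is not pseudo-Anosov. If $\Gamma$ acts trivially on $H_*(N)$, then $\varphi$ has no pseudo-Anosov piece.
\end{thm}

We suppose the contrary, and pass to further iterates when convenient. Each $g\in G$ determines a lift $\varphi_g$ of a power of $\varphi$, namely the one inducing the same automorphism of $\Gamma$. This defines an action of $G$ on $\HH^2$ by quasi-isometries, and hence on the circle at infinity $S^1$. So $G$ acts on the compact space $\ol X=\wh X\cup S^1$, in which $x_i\to\zeta\in S^1$ means $\hat p(x_i)\to\zeta$.

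\subsection{A covering of the surface}
We recall the Nielsen-Thurston picture; see~\cite{CB,HT}. Each pseudo-Anosov piece is filled by two transverse measured geodesic laminations, unstable and stable. Every half-leaf is dense in its lamination, and $\varphi$ rescales the measures by the dilatation and its inverse. Let $\lambda^u,\lambda^s\subset\HH^2$ be the preimages of the unions of these laminations over all pieces. We choose complementary regions $R^u$ of $\lambda^u$ and $R^s$ of $\lambda^s$, with a common stabilizer $H_0\subset\Gamma$, as follows.
\begin{itemize}
\item If $\varphi$ is pseudo-Anosov, they are the two ideal polygons associated with a singularity. Each has at least three vertices, and $H_0=1$.
\item Otherwise they are associated with a component $S_0$, possibly an annulus, of the complement of the pseudo-Anosov pieces. Then $H_0=\pi_1(S_0)$, and both $R^u/H_0$ and $R^s/H_0$ have a crown with at least one ideal vertex for each boundary curve of $S_0$.
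\end{itemize}
Let $\wh A$ and $\wh B$ be the sets of ideal vertices of $R^u$ and $R^s$, and let $L_0$ be the limit set of $H_0$. The ideal boundaries of the two regions are
\[
L^u=\wh A\cup L_0,\qquad L^s=\wh B\cup L_0 .
\]
The points of $\wh A$ and $\wh B$ alternate along each component of $S^1\setminus L_0$. For each component, some lift of an iterate of $\varphi$ preserves $R^u$, $R^s$ and the component, and has exactly these points as its fixed points there. Those in $\wh A$ are attracting and those in $\wh B$ are repelling.

If $H_0=1$, put $H=1$. Otherwise $H_0$ is free, hence residually finite, and we choose a characteristic subgroup $H\subset H_0$ of finite index which contains neither $c$ nor $c^2$ for any boundary curve $c$ of $S_0$. In both cases of Theorem \ref{t:pA}, {\em the group $H$ acts trivially on $H_*(\wh X)=H_*(N)$}. Consider the compact surface
\[
\ol\Sigma_H=\bigl(\HH^2\cup(S^1\setminus L_0)\bigr)/H,
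\]
and let $A,B\subset\partial\ol\Sigma_H$ be the finite images of $\wh A,\wh B$. By construction, {\em every boundary circle contains at least three points of $A$}. After passing to an iterate, $\varphi$ lifts to a homeomorphism $\varphi_H$ of $\ol\Sigma_H$ which fixes $A\cup B$ pointwise, moves every other boundary point from $B$ towards $A$, and is homotopic to a multitwist. It acts unipotently on $H_1(\ol\Sigma_H)$, and therefore on $H_1(\ol\Sigma_H,A)$.

For $\hat b\in\wh B$, let $J(\hat b)$ be the component of $S^1\setminus L^u$ containing $\hat b$. It meets $L^s$ only in $\hat b$. Its two endpoints lie in $\wh A$ and are called {\em adjacent} to $\hat b$. Arcs $J(b)\subset\partial\ol\Sigma_H$ and adjacency between $A$ and $B$ are defined in the same way. For adjacent $\hat a,\hat b$, put
\[
S(\hat a,\hat b)=\{g\in G:\ g\hat a\text{ and }g(L^u\setminus\{\hat a\})\text{ lie in different components of }J(\hat b)\setminus\{\hat b\}\}.
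\]

\begin{lem}\label{l:span}
The identity of $H_*(\wh X)$ is a linear combination of the maps $g_*$, $g\in S(\hat a,\hat b)$.
\end{lem}
\begin{proof}
We first show that $S=S(\hat a,\hat b)$ is not empty. Let $\ell_1,\ell_2$ be the sides of $R^u$ ending at $\hat a$, and let $m$ be a side of $R^s$ ending at $\hat b$. They lie over the same pseudo-Anosov piece. By density of half-leaves, there is $\gamma\in\Gamma$ such that $m$ crosses both $\gamma\ell_1$ and $\gamma\ell_2$, as close to $\hat b$ as we wish. The crossing angles are bounded below, and $\gamma R^u$ lies on the $\hat b$-side of the leaf crossed first. So we can achieve $\gamma L^u\subset J(\hat b)$. The geodesic $m$ separates $\gamma\hat a$ from the rest of $\gamma L^u$, and its other endpoint lies outside $J(\hat b)$. Hence $\gamma\in S$.

Let $t\in G$ be a lift of $f$ such that $\varphi_t$ covers $\varphi_H$ and fixes $\hat b$, and let $g,g'\in S$. As $k\to\infty$, the sets $t^kg'\{\hat a\}$ and $t^kg'(L^u\setminus\{\hat a\})$ converge to different endpoints of $J(\hat b)$. One endpoint is $\hat a$, and the other lies in $L^u\setminus\{\hat a\}$. So $gt^kg'\in S$ for all $k\geq k_0$, say. By the Cayley-Hamilton theorem, the identity is a linear combination of the $t_*^k$, $k\geq k_0$. Thus $g_*g'_*$ lies in the linear span of $S$. This span is therefore closed under products. It contains an invertible map, and hence the identity.
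\end{proof}

\subsection{The lifted dynamics}
Let $q\colon\wh X\to Y=\wh X/H$ be the quotient map and $F\colon Y\to Y$ the lift of $f$ corresponding to $\varphi_H$. It extends by $\varphi_H$ to a homeomorphism of the compact space $\ol Y=Y\cup\partial\ol\Sigma_H=(\ol X\setminus L_0)/H$.

\begin{lem}\label{l:attract}
In $\ol Y$, the points of $A$ are attracting and the points of $B$ are repelling.
\end{lem}
\begin{proof}
Let $t\in G$ be a lift of $F$ fixing $\hat a\in\wh A$. Take a leaf $m_0$ of $\lambda^s$ which crosses a side of $R^u$ ending at $\hat a$, close to $\hat a$. Apply $t^n$ to its endpoints to obtain leaves $m_n$. They bound nested half-planes $\Pi_n$ shrinking to $\hat a$. The measure of the leaves separating $m_n$ from $m_{n+1}$ is a positive constant times the $n$-th power of the dilatation. Geodesic segments of bounded length have bounded transverse measure, so $d(m_n,m_{n+1})\to\infty$.

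By stability of quasi-geodesics, $\hat p\,t^j(\hat p^{-1}\Pi_n)$ lies within a distance of $\Pi_{n+j}$ that is bounded independently of $n$, for $j=1,2$. Thus, for large $n$, the map $t$ sends $\hat p^{-1}\Pi_n$ into itself and $t^2$ sends it into $\hat p^{-1}\Pi_{n+1}$. So $\hat a$ is attracting. The argument for $B$ is symmetric.
\end{proof}

Let $K$ be the set of points of $\ol Y$ which converge neither to $A$ in the future nor to $B$ in the past. It is compact and contained in $Y$. It contains every compact invariant subset of $Y$, so it is locally maximal. Let $\mathcal B$ be the finite collection of basic sets in its spectral decomposition. Passing to an iterate, we assume that they are mixing. A point of $Y$ which does not converge to $A$ has its $\omega$-limit set in $K$, so it lies in $W^s(\Lambda)$ for a unique $\Lambda\in\mathcal B$. The symmetric statement holds in the past. Unstable leaves are dense in a mixing basic set, so (P) gives the usual inclination property for $\Lambda\in\mathcal B$:
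\begin{itemize}
\item[(I)] If an unstable leaf $W$ meets $W^s(\Lambda)$ and a stable leaf $W'$ meets $W^u(\Lambda)$, then $F^k(W)$ meets $W'$ for some $k\geq0$.
\end{itemize}

Write $\Lambda\geq\Lambda'$ if $W^u(\Lambda)$ meets $W^s(\Lambda')$. This relation is transitive by (I). Call $D\subset\mathcal B$ a {\em lower set} if $\Lambda\in D$ and $\Lambda\geq\Lambda'$ imply $\Lambda'\in D$. Put $W^u(D)=\bigcup_{\Lambda\in D}W^u(\Lambda)$, define $W^s(D)$ likewise, and let
\[
\mathcal O(D)=W^s(D)\cup\{y\in Y: F^ny\to A\}.
\]
In particular $\mathcal O(\mathcal B)=Y$. We write $\wh W^u$ and $\wh W^s$ for the preimages of $W^u$ and $W^s$ under $q$.

For a lower set $D$, the set $W^u(D)\cup A$ is compact. Indeed, a point in its closure does not converge to $B$ in the past. So it lies in $A$ or in some $W^u(\Lambda')$. In the latter case the closure meets $\Lambda'$, and $\Lambda'\in D$ by (P). In the same way $W^s(\mathcal B\setminus D)\cup B$ is compact. These two invariant sets are disjoint, and every other orbit in $\ol Y$ runs from the second to the first. So they form an attractor-repeller pair. We record three consequences.
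\begin{itemize}
\item[(A1)] $\mathcal O(D)$ is open, and $W^u(D)\cup A$ uniformly attracts every compact subset of $\ol Y$ that misses $W^s(\mathcal B\setminus D)\cup B$.
\item[(A2)] $\wh W^u(D)\cup L^u$ and $\wh W^s(\mathcal B)\cup L^s$ are closed in $\ol X$.
\item[(A3)] Orbit segments which begin and end in a compact set $C\subset Y$ stay in a compact subset of $Y$. Indeed, the closures of the forward and backward orbits of $C$ lie in $Y\cup A$ and $Y\cup B$ respectively.
\end{itemize}

\subsection{The homology carried by lower sets}
Let $U_0\subset Y$ be the preimage of a union of small disjoint closed half-planes around the points of $A$, as in Lemma \ref{l:attract}. Then $F\colon U_0\to U_0$ is a homotopy equivalence and $\mathcal O(\emptyset)=\bigcup_nF^{-n}(U_0)$. Hence $H_*(Y,\mathcal O(\emptyset))=H_*(Y,U_0)$. The homology of $(\ol\Sigma_H,A)$ is concentrated in degree one, and $H$ acts trivially on $H_*(\wh X)$. So the Leray-Serre spectral sequence gives
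\begin{equation}\label{eq:Kunneth}
H_k(Y,\mathcal O(\emptyset))=H_1(\ol\Sigma_H,A)\otimes H_{k-1}(\wh X),\qquad F_*=(\varphi_H)_*\otimes T,
\end{equation}
where $T$ is induced by any lift of $F$ to $\wh X$. This group is not zero for $k=1$, so $\mathcal B\neq\emptyset$.

Let $\mu=\max_{\Lambda\in\mathcal B}e^{h(\Lambda)}$, and call $\Lambda$ {\em dominant} if it attains the maximum. The {\em $\mu$-part} of a finite-dimensional real vector space with an endomorphism is the invariant summand belonging to the eigenvalues of modulus $\mu$. Taking $\mu$-parts is exact. Let $V$ be the $\mu$-part of $H_{u-1}(\wh X)$ under $T$. Since $(\varphi_H)_*$ is unipotent, the $\mu$-part of $H_u(Y,\mathcal O(\emptyset))$ is
\[
E=H_1(\ol\Sigma_H,A)\otimes V.
\]
For a lower set $D$, let $E(D)$ be the intersection of $E$ with the image of $H_u(\mathcal O(D),\mathcal O(\emptyset))$.

\begin{prop}\label{p:lattice}
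Let $D,D'$ be lower sets. Then $H_*(\mathcal O(D),\mathcal O(\emptyset))$ is finite-dimensional, and:
\begin{itemize}
\item[(a)] $E(D\cup D')=E(D)+E(D')$ and $E(D\cap D')=E(D)\cap E(D')$;
\item[(b)] $E(D)=0$ if $D$ contains no dominant set, and $E(D)=E$ if it contains all of them;
\item[(c)] $V\neq0$.
\end{itemize}
\end{prop}
\begin{proof}
Triangulate $(Y,U_0)$ finely, and choose a finite subcomplex $Q\subset\mathcal O(D)$ such that $Q\cup U_0$ is a neighborhood of $W^u(D)$. By (A1), a high power of the automorphism $F_*$ maps any finite-dimensional subspace of $H_*(\mathcal O(D),\mathcal O(\emptyset))$ into the image of the finite-dimensional space $H_*(Q\cup U_0,U_0)$. This proves finite-dimensionality.

Let $D_1\subsetneq D_2$ be lower sets, and let $h$ be the largest entropy of a set in $D_2\setminus D_1$. We claim that
\begin{equation}\label{eq:gap}
\text{the spectral radius of $F_*$ on $H_k(\mathcal O(D_2),\mathcal O(D_1))$ is at most }\kappa^{|k-u|}e^h .
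\end{equation}
Choose a forward invariant open neighborhood $U\subset\ol Y$ of the attractor $W^u(D_1)\cup A$ whose closure lies in its basin. By Poincar\'e duality, a class $\xi\in H_k(\mathcal O(D_2),\mathcal O(D_1))$ is represented by a compactly supported $(d-k)$-form $\theta$ on $\mathcal O(D_2)$ with $\supp d\theta\subset\mathcal O(D_1)$. A class $\eta\in H^k(\mathcal O(D_2),\mathcal O(D_1))$, restricted to $(\mathcal O(D_2),U\cap Y)$, is represented by a closed $k$-form $\omega$ vanishing on $U\cap Y$. For large $n$ we have $F^n(\supp d\theta)\subset U$, and then
\[
\langle\eta,F^n_*\xi\rangle=\pm\int\theta\wedge(F^n)^*\omega .
\]
Let $C$ be the closure of the forward orbit of $\supp\theta$, with $U$ removed. By (A1), it is a compact subset of $\mathcal O(D_2)$, and the only basic sets it meets belong to $D_2\setminus D_1$. The integrand vanishes outside $C_n$. So Lemma \ref{l:upper} (b) proves (\ref{eq:gap}).

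By (\ref{eq:gap}), the $\mu$-part of $H_*(\mathcal O(D_2),\mathcal O(D_1))$ is concentrated in degree $u$, and it vanishes if $D_2\setminus D_1$ contains no dominant set. The exact sequence of the triple $(Y,\mathcal O(D),\mathcal O(\emptyset))$ now proves (b). It also identifies $E(D)$ with the $\mu$-part of $H_u(\mathcal O(D),\mathcal O(\emptyset))$. The Mayer-Vietoris sequence then reduces to
\[
0\longrightarrow E(D\cap D')\longrightarrow E(D)\oplus E(D')\longrightarrow E(D\cup D')\longrightarrow0,
\]
which proves (a).

For (c), let $P\subset Y$ be the union of $U_0$ and the preimage of a large closed neighborhood of the convex core of $\HH^2/H$ (a large disc if $H=1$). By (A1), $F^n(P)\subset P$ and $F^n(U_0)\subset\operatorname{int}U_0$ for large $n$. So $F^n$ induces a self-map of the finite complex $P/U_0$ which is constant near the base point. The reduced homology of $P/U_0$ is $H_*(Y,\mathcal O(\emptyset))$, and the Lefschetz formula reads
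\[
\sum_k(-1)^k\operatorname{tr}\bigl(F^n_*\mid H_k(Y,\mathcal O(\emptyset))\bigr)=(-1)^u\,\#\Fix(F^n).
\]
Since $\#\Fix(F^n)^{1/n}\to\mu$, there is an eigenvalue of modulus at least $\mu$. By (\ref{eq:gap}), it has modulus $\mu$ and occurs in degree $u$. Hence $E\neq0$.
\end{proof}

\subsection{Translating cycles}
Orient the arcs $J(b)$ as parts of $\partial\ol\Sigma_H$. For $b\in B$ and $v\in H_{u-1}(\wh X)$, put $e_b(v)=[J(b)]\otimes v$. For $a\in A$, define $\partial_a\colon H_u(Y,\mathcal O(\emptyset))\to H_{u-1}(\wh X)$ by $\partial_a(\sigma\otimes v)=n_a(\sigma)v$, where $n_a(\sigma)$ is the coefficient of $a$ in $\partial\sigma$. Thus $\partial_a\xi$ is the class of the part of the boundary of $\xi$ near $a$. The arcs $J(b)$ together bound $\ol\Sigma_H$, and the coefficients of $\partial\sigma$ add up to zero. Hence
\begin{equation}\label{eq:relations}
\sum_{b\in B}e_b=0,\qquad\sum_{a\in A}\partial_a=0,\qquad\partial_ae_b=\pm\id\ \text{ if $a$ is adjacent to $b$}.
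\end{equation}

\begin{lem}\label{l:translate}
Let $\hat a,\hat b$ be adjacent, with images $a\in A$, $b\in B$, and let $D$ be a lower set. Then
\[
D[\hat a,\hat b]=\{\Lambda\in\mathcal B:\ \wh W^s(\Lambda)\text{ meets }g\wh W^u(D)\text{ for some }g\in S(\hat a,\hat b)\}
\]
is a lower set, and $e_b(\partial_a\xi)\in E(D[\hat a,\hat b])$ for every $\xi\in E(D)$.
\end{lem}
\begin{proof}
The set $D'=D[\hat a,\hat b]$ is a lower set by (I). Fix $g\in S(\hat a,\hat b)$. Choose two disjoint closed arcs in $\ol{J(\hat b)}\setminus\{\hat b\}$, each containing an endpoint of $J(\hat b)$, such that the first contains $g\hat a$ and the second contains $g(L^u\setminus\{\hat a\})$. Thicken them to disjoint open half-discs in $\HH^2\cup S^1$, with preimages $\Omega,\Omega'\subset\ol X$. The basin of $A$ is open and contains $\partial\ol\Sigma_H\setminus B$. So we can take the half-discs thin enough that $\Omega$ and $\Omega'$ project into this basin.

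By definition of $D'$, the compact set $g(\wh W^u(D)\cup L^u)$ lies in the open set $q^{-1}\mathcal O(D')\cup\Omega\cup\Omega'$. Apply a high power of $F$ to cycles representing a basis of $H_u(\mathcal O(D),\mathcal O(\emptyset))$; the images again represent a basis. By (A1), we can thus represent $\xi$ by a chain $z$ in any given neighborhood of $W^u(D)\cup A$, with $\partial z$ in any given neighborhood of $A$. Let $\hat z$ be the full preimage of $z$, a locally finite chain in $\wh X$. If the neighborhoods are small enough, then:
\begin{itemize}
\item $g\hat z$ lies in $q^{-1}\mathcal O(D')$;
\item $g$ maps the part of $\partial\hat z$ near $\hat a$ into $\Omega$, and the rest of $\partial\hat z$ into $\Omega'$.
\end{itemize}
The $H$-translates of a compact set accumulate only on $L_0$, and $gL_0\subset\Omega'$. So all but finitely many simplices of $g\hat z$ lie in $\Omega'$. Discard the simplices that lie in $\Omega'$. What remains is a finite relative cycle of the pair $(\wh X,(\Omega\cup\Omega')\cap\wh X)$, whose boundary in $\Omega$ represents $g_*\partial_a\xi$.

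This pair is homotopy equivalent to $([0,1],\{0,1\})\times N$, with $[0,1]$ running parallel to $J(\hat b)$. So the projection of our cycle to $Y$ represents $\pm e_b(g_*\partial_a\xi)$, and it lies in $\mathcal O(D')$. This holds for every $g\in S(\hat a,\hat b)$. By Lemma \ref{l:span}, the class $e_b(\partial_a\xi)$ also comes from $H_u(\mathcal O(D'),\mathcal O(\emptyset))$. It lies in $E$ because $\partial_a\xi\in V$.
\end{proof}

\subsection{Proof of Theorem \ref{t:pA}}
Let $D_*$ be the smallest lower set containing all dominant sets. For each $b\in B$, choose a lift $\hat b$ and a point $\hat a_b$ adjacent to $\hat b$, and put $D_b=D_*[\hat a_b,\hat b]$. We have $E(D_*)=E$ by Proposition \ref{p:lattice} (b). Applying Lemma \ref{l:translate} to $\xi=e_b(v)$ and using (\ref{eq:relations}), we obtain
\begin{equation}\label{eq:contains}
e_b(V)\subset E(D_b).
\end{equation}

\begin{prop}\label{p:adjacent}
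If $a\in A$ is not adjacent to $b$, then $\partial_a$ vanishes on $E(D_b)$.
\end{prop}
\begin{proof}
Suppose that $\partial_a\xi\neq0$ for some $\xi\in E(D_b)$. Choose a lift $\hat a$ of $a$ and a point $\hat b'\in\wh B$ adjacent to it. By Lemma \ref{l:translate}, $E(D_b[\hat a,\hat b'])\neq0$, so $D_b[\hat a,\hat b']$ contains a dominant set $\Lambda_2$. Unwinding the definitions, we find $\Lambda\in D_b$, $\Lambda_1\in D_*$, $g_1\in S(\hat a_b,\hat b)$ and $g_2\in S(\hat a,\hat b')$ with
\[
g_1\wh W^u(\Lambda_1)\cap\wh W^s(\Lambda)\neq\emptyset,\qquad\wh W^u(\Lambda)\cap g_2^{-1}\wh W^s(\Lambda_2)\neq\emptyset .
\]
By (I), a stable leaf that meets $W^u(\Lambda_1)$ also meets the unstable set of every basic set above $\Lambda_1$. So we may take $\Lambda_1$ to be dominant. Now project the two intersections to $Y$ and apply (I) at $\Lambda$. Lifting back, we find a lift $t\in G$ of some $F^k$ such that
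\begin{equation}\label{eq:meet}
g\wh W^u(\Lambda_1)\cap\wh W^s(\Lambda_2)\neq\emptyset,\qquad\text{where }g=g_2tg_1 .
\end{equation}

We next locate these two sets at infinity. First, $tg_1L^u\subset J(t\hat b)$. Since $t\hat b$ is a lift of $b$, the point $\hat a$ is not an endpoint of $J(t\hat b)$. Second, let $I$ be the complement in $S^1$ of the component of $J(\hat b')\setminus\{\hat b'\}$ that contains $g_2(L^u\setminus\{\hat a\})$. The closed arc $I$ contains $L^s$, and $g_2^{-1}I$ meets $L^u$ exactly in $\hat a$. So $g_2^{-1}I$ contains a point outside $J(t\hat b)$ but neither of its endpoints. It is therefore disjoint from the closure of $J(t\hat b)$. We conclude that $gL^u$ and $L^s$ lie in disjoint closed arcs.

Enlarge these arcs slightly, and let $\Pi,\Pi'$ be the half-planes they bound. These are a positive distance apart. By (A2), the two sets in (\ref{eq:meet}) lie over $\Pi$ and $\Pi'$ respectively, apart from bounded subsets. In $\wh X\cong\HH^2\times N$, contract $\HH^2$ along geodesics to a point of $\Pi$, respectively $\Pi'$, and cut off the contraction outside a large ball. Since half-planes are convex, this moves the two sets entirely over $\Pi$ and $\Pi'$. So they are separable.

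Finally, $g$ is the product of some $\gamma\in\Gamma$ and a lift of a power of $F$. Hence $g\wh W^u(\Lambda_1)=\gamma\wh W^u(\Lambda_1)$. By (A3), Theorem \ref{t:disjoint} applies, and it contradicts (\ref{eq:meet}).
\end{proof}

Fix $b\in B$ and $0\neq v\in V$. By (\ref{eq:relations}) we have $e_b(v)=-\sum_{b'\neq b}e_{b'}(v)$. So (\ref{eq:contains}) and Proposition \ref{p:lattice} (a) give
\[
e_b(v)\in E(D_b)\cap E\Bigl(\bigcup_{b'\neq b}D_{b'}\Bigr)=\sum_{b'\neq b}E(D_b\cap D_{b'}).
\]
Every boundary circle contains at least three points of $A$. Hence at most one point of $A$ is adjacent to both $b$ and $b'$. By Proposition \ref{p:adjacent}, all but at most one of the maps $\partial_a$ vanish on $E(D_b\cap D_{b'})$. Since $\sum_a\partial_a=0$, they all vanish there. Thus $\partial_ae_b(v)=0$ for every $a\in A$, contrary to (\ref{eq:relations}). This proves Theorem \ref{t:pA}.\qed

\section{Proofs of Theorems \ref{t:main1}, \ref{t:main2} and \ref{t:main3}}\label{s:proofs}

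Theorem \ref{t:main3} follows from Proposition \ref{p:descend} (b) and Theorem \ref{t:inner}. Theorem \ref{t:main1} is the case of a trivial bundle in Theorem \ref{t:main2}.

\subsection{Proof of Theorem \ref{t:main2}}
Suppose that $f\colon X\to X$ is Anosov. By Section \ref{ss:bundles} and Proposition \ref{p:descend} (a), we may assume that $M$, $E^s$ and $E^u$ are oriented and that $f$ descends. If the original monodromy is finite, we may also assume that $\Gamma$ acts trivially on $H_*(N)$.

If $\dim M\geq3$, then $\Out(\Gamma)$ is finite by work of Paulin, Bestvina-Feighn and Bowditch; see the proof of \cite[Corollary 4.5]{GL}. This contradicts Theorem \ref{t:inner}. So let $M=\Sigma$ be a surface, with $\varphi$ in normal form as in Section \ref{s:pA}.

\subsection*{Case I: The monodromy is finite}
By Theorem \ref{t:pA}, $\varphi$ is a multitwist, so $\varphi_*$ is unipotent. The map $f$ is homotopic to a fiber preserving map over $\varphi$. It acts on the Leray-Serre spectral sequence $E^2_{i,j}=H_i(\Sigma)\otimes H_j(N)$ by $\varphi_*\otimes T$, where $T$ is the induced automorphism of $H_*(N)$. Let $\rho$ be the spectral radius of $T$, and let $j$ be the least degree in which it is attained. We have
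\[
E^\infty_{1,j}=E^2_{1,j},\qquad E^\infty_{0,j}=E^2_{0,j}/d^2(E^2_{2,j-1}),
\]
and all eigenvalues on $E^2_{2,j-1}$ have modulus less than $\rho$. So the spectral radius of $f_*$ is $\rho$, and it is attained in both degrees $j$ and $j+1$. This contradicts Corollary \ref{c:gap}.

\subsection*{Case II: $f$ is transitive}
By Theorem \ref{t:pA}, $\varphi$ is not pseudo-Anosov, so it preserves an essential simple closed curve. Through $g\mapsto\varphi_g$, the group $G$ acts on the tree dual to the lifts of this curve, which we subdivide to avoid inversions. The subgroup $\Gamma$ has no fixed point in this tree.

Fix a small $\delta>0$. For $y,y'\in\wh X$, write $y\to_gy'$ if $g=g_n\cdots g_1$ is a product of $n\geq1$ lifts of $f$ and there are points $y=y_0,\dots,y_n=y'$ with $d(g_iy_{i-1},y_i)<\delta$ for all $i$. Since $f$ is transitive, such a $g$ exists for any $y$ and $y'$. Fix $x\in\wh X$. The set $\mathcal P=\{g:x\to_gx\}$ is a semigroup, and we let $G_0$ be the group it generates.

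Given $y$, choose $g'$ with $y\to_{g'}x$. Then $x\to_gy$ implies $g'g\in\mathcal P$. So all such $g$ lie in one left coset of $G_0$. This coset is a locally constant function of $y$, hence it is always $G_0$. Since $x\to_gy$ implies $x\to_{\gamma g}\gamma y$ for $\gamma\in\Gamma$, we obtain $\Gamma\subset G_0$. Thus $\Gamma$ lies in a group generated by finitely many elements $s_1,\dots,s_m$ of $\mathcal P$.

Periodic pseudo-orbits are shadowed by periodic orbits, so every $g\in\mathcal P$ has a fixed point in $\wh X$. By Lemma \ref{l:Nielsen}, $\varphi_g$ has a fixed point in $\HH^2$, and therefore in the tree. This applies to all $s_i$ and all $s_is_j$. By Serre's lemma \cite[Section I.6.5]{Serre}, the $s_i$ then have a common fixed point in the tree. That point is fixed by $\Gamma$, a contradiction.\qed

\subsection{Examples}

\begin{ex}[Products]
For $g\geq2$, none of $\Sigma_g\times\Sigma_h$, $\Sigma_g\times T^n$ and $\Sigma_g\times S^3\times S^3$ supports an Anosov diffeomorphism. Neither does $M\times N$, where $M$ is any closed locally symmetric space of non-compact type and $N$ is any closed manifold. Indeed, a finite cover of $M$ is a product of irreducible spaces. A two-dimensional factor is covered by Theorem \ref{t:main1}. Any other factor satisfies the hypotheses of Theorem \ref{t:main3}, by Mal'cev's theorem, Borel density and Mostow rigidity.
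\end{ex}

\begin{ex}[Bundles]
Sphere bundles and bundles with compact Lie structure group have finite monodromy. So the unit tangent bundle of a closed negatively curved manifold supports no Anosov diffeomorphism, although it carries an Anosov flow. No surface bundle over a closed hyperbolic surface, and in particular no Kodaira fibration, supports a transitive Anosov diffeomorphism.
\end{ex}

\end{document}
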